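# Induced subgraphs of Paley graphs beyond the ½ log₂ q barrier

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Paley graph of order $q$ contains the expected number of induced copies of every graph on $(1-o(1))\log_2q$ vertices, and of almost every graph on $(2-o(1))\log_2q$ vertices. The first constant is best possible when $q$ is a square, and the second is best possible for all $q$. In particular, every Paley graph has a clique of size $(1-o(1))\log_2q$. The main step bounds the number of graphs $F$ for which the character sum $\sum_x\prod_{ij\in F}\chi(x_i-x_j)$ is large.

## 1. Introduction

Basak, Bhamidi, Chakraborty and Nobel [3] ask for which growing $k$ a pseudo-random graph contains every $k$-vertex graph as often as a random graph does, and what the fundamental limits are. We answer this for the standard example. For a prime power $q\equiv1\pmod 4$, the *Paley graph* $P_q$ has vertex set $\mathbb F_q$, and $x\sim y$ when $\chi(x-y)=1$, where $\chi$ is the quadratic character. Throughout, $L=\log_2q$.

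### Previous results

Bollobás and Thomason [5] and Blass, Exoo and Harary [4], following Graham and Spencer [13], deduced from Weil's bound that $P_q$ contains every graph on $(\frac12-o(1))L$ vertices as an induced subgraph. Asymptotic counts in the same range follow from Thomason [21] and from [3]. To my knowledge, the constant $\frac12$ has not been improved in either statement.

Degree and codegree information cannot improve the counting statement. There are $n$-vertex graphs with all degrees $n/2+O(1)$ and all codegrees $n/4+O(1)$ that have far too many cliques of size $(\frac12+\varepsilon)\log_2n$ [3, 21].

For the clique number, Cohen [8] proved $\omega(P_q)\ge(\frac12-o(1))L$. As $P_q$ is self-complementary, a Ramsey bound $R(k,k)\le c^{k+o(k)}$ gives the constant $1/\log_2c$. This is about $0.52$ by [6, 14], and about $0.55$ for the recently announced values of $c$ near $3.5$ (see the references in [7]). Larger cliques are known for special $q$, such as squares and an infinite set of primes [12].

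### New results

For a graph $H$ on $[k]$, let $N(H)$ be the number of induced embeddings of $H$ in $P_q$. Put
$$r(H)=\frac{N(H)}{(q)_k\,2^{-\binom k2}},\qquad (q)_k=q(q-1)\cdots(q-k+1).$$
This is the ratio of the number of induced copies of $H$ in $P_q$ to the expected number in $G(q,\frac12)$.

**Theorem 1.** Let $0<\varepsilon<1$, and let $q$ be sufficiently large in terms of $\varepsilon$.

**(a)** If $k\le(1-\varepsilon)L$, then $|r(H)-1|\le2q^{-\varepsilon/20}$ for every graph $H$ on $[k]$.

**(b)** If $k\le(2-\varepsilon)L$, then $|r(H)-1|\le3q^{-1/40}$ for all but a fraction $q^{-\varepsilon L/200}$ of the graphs $H$ on $[k]$. Moreover, the labelled graph induced by $k$ random distinct vertices of $P_q$ is within total variation distance $q^{-\varepsilon/80}$ of $G(k,\frac12)$.

In particular,
$$\omega(P_q)\ge(1-o(1))\log_2q .$$
Paley graphs of order $2^{k+o(k)}$, rather than $4^{k+o(k)}$, contain all $k$-vertex graphs. Those of order $2^{k/2+o(k)}$ contain almost all of them. For comparison, the smallest graph containing all $k$-vertex graphs has order $(1+o(1))2^{(k-1)/2}$ [1].

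**Sharpness.** Any graph of order $q$ contains at most $q^k$ of the $2^{\binom k2}$ labelled graphs on $[k]$. So the constant $2$ in (b) is optimal.

If $q$ is a square, the subfield $\mathbb F_{\sqrt q}$ is a clique. For $k=\lceil(1+\varepsilon)L\rceil$ this gives $r(K_k)\ge\frac12q^{-k/2}2^{\binom k2}\to\infty$. So the constant $1$ in (a) is optimal.

For primes, I do not know whether (a) extends further. A bound $r(K_k)\le2$ at this value of $k$ would give $\omega(P_q)=O(q^{(1-\varepsilon)/2})$, whereas the best known upper bound has order $\sqrt q$ [15]. No optimality is claimed for the clique bound, or for the mere existence of all $k$-vertex graphs.

### The main technical theorem

For a finite set $V$, let $A(V)$ be the commutative graded $\mathbb F_2$-algebra with degree-one generators $e_{ij}=e_{ji}$, for distinct $i,j\in V$, and relations
$$e_{ij}^2=0,\qquad e_{ij}e_{jl}+e_{jl}e_{li}+e_{li}e_{ij}=0 .$$
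By Arnold's theorem [2], this is the mod 2 cohomology ring of the space of injections $V\to\mathbb C$. The integral cohomology of that space is free of total rank $|V|!$.

For a graph $F$ on $V$, put $\omega_F=\sum_{ij\in F}e_{ij}$. Multiplication by $\omega_F$ makes $A(V)$ a complex, the *Aomoto complex*. Let $m(F)$ be the least degree in which it has nonzero cohomology, with $m(F)=\infty$ if it is exact.

**Theorem 2.** For every $\theta>0$ there is $C_\theta$ such that, for all $k$ and all real $m\ge0$, at most $C_\theta\,2^{km/2+\theta k^2}$ graphs $F$ on $[k]$ satisfy $m(F)\le m$.

Section 2 deduces Theorem 1 from Theorem 2. The proof of Theorem 2 has three parts.

1. Cohomology in low degree forces some edges of $F$ to be nearly determined by the others (Section 3).
2. Such cohomology is inherited by suitable halves of the vertex set, and the halves can be chosen to bisect prescribed sets (Section 4).
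3. An entropy argument combines the constraints from many independent halvings (Section 5).

Bounding character sums through the homology of configuration spaces is an established method; see [11, 17] and the references there. Lemma 6 below can be viewed as a Borsuk–Ulam version of the splitting of bar complexes used by Ma [17].

## 2. Theorem 2 implies Theorem 1

For a graph $F$ on $[v]$, write $F_{ij}\in\{0,1\}$ for its edge indicators, and put
$$S_F=\sum_{\substack{x\in\mathbb F_q^v\\ x_i\text{ distinct}}}\ \prod_{ij\in F,\ i<j}\chi(x_i-x_j)=\sum_{x\in\mathbb F_q^v}\ \prod_{i<j}\chi(x_i-x_j)^{2-F_{ij}} .$$

**Lemma 3.** For $v\ge2$ we have $|S_F|\le v!\,q^{v-m(F)/2}$.

*Proof.* Let $X$ be the scheme of $v$-tuples of distinct points of the affine line over $\mathbb Z[1/2]$. Let $Y\to X$ be the étale double cover $y^2=\prod_{ij\in F,\,i<j}(x_i-x_j)$. Then $S_F=|Y(\mathbb F_q)|-|X(\mathbb F_q)|$.

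By the trace formula, $S_F$ is the alternating sum of the Frobenius traces on the anti-invariant parts $H^i_c(Y_{\overline{\mathbb F}_q},\mathbb Q_\ell)^-$. By Deligne [9, 3.3.4], the eigenvalues in degree $i$ have absolute value at most $q^{i/2}$.

The scheme $X\cong\mathbb A^1\times\mathbb G_m\times M_{0,v+1}$ is the complement of a relative normal crossings divisor in the smooth proper scheme $\mathbb P^1\times\mathbb P^1\times\overline M_{0,v+1}$. The cover $Y$ is tame. In this situation the Betti numbers of $X$ and $Y$ in odd characteristic equal those over $\mathbb C$ ([10]; compare [11, Proposition 7.7]). By Poincaré duality, the anti-invariant part in degree $2v-j$ has dimension $b_j(Y(\mathbb C))-b_j(X(\mathbb C))$.

Over $\mathbb C$, the double cover has characteristic class $\omega_F$. Its Gysin sequence gives
$$b_j(Y(\mathbb C))\le\dim H^j(Y(\mathbb C),\mathbb F_2)=b_j(X(\mathbb C))+\dim H^j(A([v]),\omega_F).$$
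(This step is known; see [19, 22].) So the anti-invariant cohomology vanishes in degrees above $2v-m(F)$, and its total dimension is at most $v!$. ∎

We also need a crude estimate for each individual graph. We use Weil's bound: if a monic polynomial $P$ has at most $v$ distinct roots, one of them simple, then $|\sum_z\chi(P(z))|\le v\sqrt q$.

**Lemma 4.** If $F$ has no isolated vertex, then $|S_F|\le v^{2v}q^{v-v/16}$.

*Proof.* Take a maximal matching $a_1b_1,\dots,a_\nu b_\nu$ in $F$.

Suppose $\nu\le v/4$. The unmatched vertices form an independent set $I$ with $|I|\ge v/2$. Fix distinct values of the other variables. Up to sign, what remains is the sum of $\prod_{i\in I}\chi(P_i(x_i))$ over distinct $(x_i)_{i\in I}$, where each $P_i$ has a simple root and at most $v$ distinct roots.

Möbius inversion on the partitions $\pi$ of $I$ writes this sum as a combination of the products $\prod_{B\in\pi}\sum_z\prod_{i\in B}\chi(P_i(z))$. The absolute values of the coefficients sum to $|I|!$. A singleton block contributes at most $v\sqrt q$, and any other block at most $q\le q^{|B|/2}$. Hence $|S_F|\le v^{2v}q^{v-|I|/2}$, which suffices.

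Suppose $\nu>v/4$, and fix the unmatched variables. What remains has the form
$$S=\sum_{x,y\in\mathbb F_q^\nu}f(x)g(y)\prod_{i=1}^\nu\chi(P_{i,y}(x_i)),\qquad P_{i,y}(z)=\prod_j(z-y_j)^{2-F_{a_ib_j}},$$
with $|f|,|g|\le1$. By Cauchy–Schwarz,
$$|S|^2\le q^\nu\sum_{y,y'}\prod_i\Big|\sum_z\chi\big(P_{i,y}(z)P_{i,y'}(z)\big)\Big| .$$
The $i$th factor is at most $v\sqrt q$ if $y_i$ occurs only once in $(y,y')$, and is always at most $q$. If $(y,y')$ takes $2\nu-u$ distinct values, then at most $2u$ of its entries share their value with another entry. The product is then at most $v^\nu q^{\nu/2+u}$.

There are at most $v^v$ equality patterns, and a pattern with $2\nu-u$ distinct values accounts for at most $q^{2\nu-u}$ tuples. Thus $|S|^2\le v^{2v}q^{7\nu/2}$ and $|S_F|\le v^vq^{v-\nu/4}$. ∎

*Proof of Theorem 1.* Let $k\le2L$, and let $x_1,\dots,x_k$ be random distinct elements of $\mathbb F_q$. For a graph $F$ on $[k]$, put $t_F=\mathbb E\prod_{ij\in F}\chi(x_i-x_j)$. Expanding the indicator of an induced embedding gives
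$$r(H)=1+\sum_{F\ne\emptyset}(-1)^{|F\setminus H|}\,t_F. \tag{1}$$
Let $v(F)$ be the number of non-isolated vertices of $F$. We claim that for $p\in\{1,2\}$ and large $q$,
$$\sum_{F:\ v(F)=v}|t_F|^p\le q^{-\varepsilon v/40}\qquad\text{whenever } 2\le v\le(1-\varepsilon)pL. \tag{2}$$

There are at most $k^v$ choices for the set of non-isolated vertices. Fix one, regard $F$ as a graph on it, and put $\mu=\max(m(F),v/8)$. Since $(q)_v\ge q^v/2$, Lemmas 3 and 4 give $|t_F|\le2v^{2v}q^{-\mu/2}$.

There are at most $v$ possible finite values of $\mu$. By Theorem 2 with $\theta=\varepsilon/32$, the number of $F$ with a given value is at most
$$C_\theta2^{v\mu(1+16\theta)/2}\le C_\theta\, q^{p\mu(1-\varepsilon/2)/2}.$$
So the left side of (2) is at most $4C_\theta\,v\,(2L)^{5v}q^{-\varepsilon v/32}$. This proves the claim.

Part (a) follows by summing (2) over $v$ with $p=1$.

For (b), apply (2) with $p=2$ and $\varepsilon/2$ in place of $\varepsilon$. For uniformly random $H$, Parseval's identity gives $\mathbb E(r(H)-1)^2\le2q^{-\varepsilon/40}$. This implies the total variation bound.

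In the same way, the terms of (1) with $v(F)>L/2$ have a sum whose mean square is at most $2q^{-\varepsilon L/160}$. By Chebyshev's inequality, this sum exceeds $q^{-1/40}$ in absolute value for at most a fraction $q^{-\varepsilon L/200}$ of all $H$. The other terms with $F\neq\emptyset$ contribute at most $2q^{-1/40}$ for every $H$, by (2) with $p=1$ and $\varepsilon=\frac12$. ∎

## 3. Eliminating vertices

From now on, all vector spaces are over $\mathbb F_2$. We use two standard facts about $A(V)$; see [2] and [18, Chapter 3].

* We have $A(V)=\bigoplus_\pi A_\pi$, where $\pi$ runs over the partitions of $V$. Here $A_\pi$ is spanned by the monomials whose graphs have the blocks of $\pi$ as components. It lies in degree $|V|-|\pi|$, where $|\pi|$ is the number of blocks. For partitions $\pi',\pi''$ of disjoint sets, multiplication identifies $A_{\pi'}\otimes A_{\pi''}$ with $A_{\pi'\sqcup\pi''}$.
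* For $v\in V$, the algebra $A(V)$ is free over $A(V-v)$ with basis $\{1\}\cup\{e_{vj}:j\ne v\}$.

Multiplication by $e_{ij}$ kills $A_\pi$ if $i$ and $j$ lie in the same block. Otherwise it maps $A_\pi$ into $A_{\pi'}$, where $\pi'$ merges their blocks.

Our induction requires coefficients. A *module on $V$* is a finite-dimensional space $W$ with operators $\Omega_{ij}=\Omega_{ji}$, one for each pair in $V$, such that
$$\nabla=\sum_{\{i,j\}}e_{ij}\otimes\Omega_{ij}$$
satisfies $\nabla^2=0$ on $A(V)\otimes W$. Equivalently, the operators satisfy the infinitesimal braid relations $[\Omega_{ij},\Omega_{lm}]=0$ and $[\Omega_{ij},\Omega_{il}+\Omega_{jl}]=0$ for distinct indices. A module on $V$ restricts to a module on each subset of $V$.

For a graph $F$, the *twist* $W^F$ is the same space with operators $\Omega_{ij}+F_{ij}$. It is again a module. Edges of $F$ outside $V$ are ignored.

We grade the complex $\mathcal C(V,W)=(A(V)\otimes W,\nabla)$ by the **number of blocks**. Thus $A_\pi\otimes W$ has degree $|\pi|$, and $\nabla$ has degree $-1$. Write $H_j(V,W)$ for the homology. If $\mathbf 1$ is the one-dimensional module with zero operators, then
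$$H_j(V,\mathbf 1^F)=H^{|V|-j}(A(V),\omega_F). \tag{3}$$

### Eliminating one vertex

Fix $v\in V$. Put $V'=V-v$ and $\widehat W=\bigoplus_{j\in V'}e_{vj}\otimes W$, so that
$$A(V)\otimes W=\big(A(V')\otimes W\big)\oplus\big(A(V')\otimes\widehat W\big).$$
The relation $e_{vj}e_{vl}=e_{jl}(e_{vj}+e_{vl})$ shows that the second summand is a subcomplex, with differential of the form $\sum_{\{a,b\}\subset V'}e_{ab}\otimes\widehat\Omega_{ab}$. So $\widehat W$ is a module on $V'$.

The component of $\nabla$ from the first summand to the second is induced by
$$\partial:W\to\widehat W,\qquad \partial\xi=\sum_{j\in V'}e_{vj}\otimes\Omega_{vj}\xi .$$
Since $\nabla^2=0$, the map $\partial$ is a homomorphism of modules on $V'$. The complex $\mathcal C(V,W)$ is the cone of the induced map.

This cone contains $\mathcal C(V',\ker\partial)$ with degrees raised by one. The quotient is quasi-isomorphic to $\mathcal C(V',\operatorname{coker}\partial)$. Therefore
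$$H_j(V,W)\ne0\ \Longrightarrow\ H_{j-1}(V',\ker\partial)\ne0\ \text{ or }\ H_j(V',\operatorname{coker}\partial)\ne0. \tag{4}$$
The whole construction commutes with twisting by a graph on $V'$.

### Eliminating several vertices

Let $|V|\le k$, and let $v_1,\dots,v_s\in V$ be distinct. Put $V_i=V\setminus\{v_1,\dots,v_i\}$. The *forward pairs* of $v_i$ are the pairs $v_iu$ with $u\in V_i$. Let $P$ be the set of all forward pairs. For $\Gamma\subset P$, let $d^+_\Gamma(v_i)$ be the number of forward pairs of $v_i$ in $\Gamma$.

Given a graph $F$ and a set $I\subset\{v_1,\dots,v_s\}$, define modules $W_i$ on $V_i$ as follows. Start with $W_0=W$. Twist $W_{i-1}$ by the edges of $F$ that are forward pairs of $v_i$, and form the map $\partial$ at $v_i$. Let $W_i$ be its kernel if $v_i\in I$, and its cokernel otherwise.

The module $W_s$ depends on $F$ only through $F\cap P$, and $\dim W_s\le k^s\dim W$.

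**Lemma 5.**

(i) If $H_d(V,W^F)\ne0$, then $H_{d-|I|}(V_s,W_s^F)\ne0$ for some $I$.

(ii) Fix $I$, a set $\Gamma\subset P$, and the restriction of $F$ to $P\setminus\Gamma$. The number of choices of $F\cap\Gamma$ for which $W_s\ne0$ is at most
$$k^s\dim W\cdot2^{|\Gamma|-\sum_{v\in I}d^+_\Gamma(v)} .$$

*Proof.* Part (i) follows by iterating (4).

For (ii), let $\Sigma_i$ be the sum of $\dim W_i$ over all choices of $F$ on the forward pairs of $v_1,\dots,v_i$ that lie in $\Gamma$. If $v_i\notin I$, then $\Sigma_i\le k\,2^{d^+_\Gamma(v_i)}\Sigma_{i-1}$.

If $v_i\in I$, then
$$W_i=\{\xi\in W_{i-1}:\ \Omega_{v_iu}\xi=F_{v_iu}\xi\ \text{ for all }u\in V_i\}.$$
Joint eigenspaces with different systems of eigenvalues are linearly independent. So in this case $\Sigma_i\le\Sigma_{i-1}$. The number to be bounded is at most $\Sigma_s$. ∎

## 4. Halving

For a module $W$ on a set containing $T$, let $D(T,W)$ be the largest $j$ such that $H_j(T,W')\ne0$ for some composition factor $W'$ of the restriction of $W$ to $T$. Put $D(T,W)=0$ if there is no such $j$. Thus $0\le D(T,W)\le|T|$.

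Suppose that, as a module on $T$, some subquotient of a direct sum of copies of $W$ has $H_j\ne0$. Then the long exact sequence of homology gives $D(T,W)\ge j$.

**Lemma 6.** Let $T$ be partitioned into $N$ classes. There are disjoint sets $T_-,T_+\subset T$, each containing at most half of every class, such that
$$D(T_-,W)+D(T_+,W)\ge D(T,W)-N .$$

*Proof.* We may assume that $d=D(T,W)>0$. Replacing $W$ by a composition factor, we may also assume that $H_d(T,W)\ne0$.

**Step 1: a larger complex with an involution.** Triangulate the cube $Q=[0,1]^T$ by the hyperplanes $z_i=z_j$. Each open cell determines two sets, $T_-=\{i:z_i=0\}$ and $T_+=\{i:z_i=1\}$.

For a partition $\pi$ of $T$, let $Q_\pi$ be the subcomplex on which $z$ is constant on each block. It is a cube of dimension $|\pi|$. Using cellular cochains, define
$$K=\bigoplus_{\pi,\,r}C^r(Q_\pi)\otimes A_\pi\otimes W,$$
where the displayed summand has degree $|\pi|-r$.

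The differential is the cellular coboundary plus $\nabla$. Here a term of $\nabla$ that merges $\pi$ into $\pi'$ also restricts the cochain from $Q_\pi$ to $Q_{\pi'}$. Restrictions are transitive and commute with coboundaries, so the differential squares to zero.

The reflection $z\mapsto(1-z_i)_{i\in T}$ induces an involution $\sigma$ of $K$. Tensoring with the constant $0$-cochain gives a chain map $\mathcal C(T,W)\to K$ whose image is fixed pointwise by $\sigma$. Every $Q_\pi$ is contractible, so filtering by $|\pi|$ shows that this map is a quasi-isomorphism.

Call a cell *balanced* on a class if neither $T_-$ nor $T_+$ contains more than half of that class. Let $K^p$ be the part of $K$ supported on cells that are balanced on the classes $p+1,\dots,N$. Passing to a coface can only shrink $T_\pm$. Hence
$$K^0\subset K^1\subset\dots\subset K^N=K$$
are $\sigma$-stable subcomplexes.

Each quotient $K^p/K^{p-1}$ is a direct sum of two complexes exchanged by $\sigma$. They correspond to whether $T_-$ or $T_+$ holds the majority of class $p$.

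**Step 2: $H_j(K^0)\ne0$ for some $j\ge d-N$.** We use the localization argument of Smith theory. For a bounded complex $Z$ with differential $\mathrm d$ and involution $\sigma$, let $Z^h=Z[w]$. Here $w$ has degree $-1$, and the differential is $\mathrm d+w(1+\sigma)$. The functor $Z\mapsto Z^h$ is exact, and it has two further properties.

* If $H_j(Z)=0$ for all $j\ge j_0$, then the same holds for $Z^h$. This follows from the filtration by powers of $w$, which is finite in each degree. In particular, the functor preserves quasi-isomorphisms.
* If $Z=Z'\oplus\sigma Z'$ as a complex, then $w$ acts as zero on $H(Z^h)$. Indeed, let $\phi$ be the projection onto $Z'$ followed by $\sigma$. Then $\phi$ commutes with $\mathrm d$, and $\phi(1+\sigma)+(1+\sigma)\phi=1$. So $\phi$ is a null-homotopy of $w$.

By the first property, $H(K^h)=H(T,W)[w]$. By the second, $w^N$ annihilates $H((K/K^0)^h)$.

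Take $0\ne\xi\in H_d(T,W)$. The nonzero class $w^N\xi$ maps to zero in $H((K/K^0)^h)$, so it comes from $H_{d-N}((K^0)^h)$. That group is therefore nonzero. The first property now gives the assertion of Step 2.

**Step 3: extracting the two sets.** Filter $K^0$ by $|T_-|+|T_+|$. The associated graded complex is a direct sum indexed by pairs $(T_-,T_+)$ that are balanced on every class. Some summand has nonzero homology in a degree $j\ge d-N$. Fix such a summand, and put $B=T\setminus(T_-\cup T_+)$.

The partitions occurring in this summand have the form $\pi_-\sqcup\pi_B\sqcup\pi_+$, where the three parts partition $T_-$, $B$ and $T_+$. Terms of $\nabla$ joining two of these three sets act as zero.

Filter further by $|\pi_B|$. The associated graded complex is the direct sum, over $\pi_B$, of the complexes
$$C^*\big([0,1]^{\pi_B},\partial[0,1]^{\pi_B}\big)\otimes A_{\pi_B}\otimes\big(A(T_-)\otimes A(T_+)\otimes W,\ \nabla_-+\nabla_+\big),$$
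where $\nabla_\pm$ uses only pairs inside $T_\pm$. The first factor has cohomology only in cochain degree $|\pi_B|$. This exactly cancels the contribution of $\pi_B$ to the grading. So the last factor, graded by $|\pi_-|+|\pi_+|$, has nonzero homology in degree $j$.

Taking homology first with respect to $\nabla_+$, we get
$$H_{j_-}\big(T_-,H_{j_+}(T_+,W)\big)\ne0\qquad\text{for some } j_-+j_+=j .$$
In particular $D(T_+,W)\ge j_+$. As a module on $T_-$, the space $H_{j_+}(T_+,W)$ is a subquotient of a direct sum of copies of $W$. Hence $D(T_-,W)\ge j_-$. ∎

## 5. Proof of Theorem 2

Fix $0<\varepsilon<1$ and let $k\to\infty$. Implied constants in this section depend only on $\varepsilon$.

Fix a set $R\subset[k]$, a module $W$ on $R$ with $\dim W\le k^k$, and a graph $F$ on $R$. For $T\subset R$, write $D(T)=D(T,W^F)$, and let $T^{(2)}$ be the set of pairs in $T$.

### 5.1 Measuring constraints

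We measure information by Kolmogorov complexity, because the sets we consider depend on $F$. Let $\mathsf C(x\mid z)$ be the length of a shortest program that outputs $x$ on input $z$. We use three standard facts [16, Chapter 2].

* For each $z$, fewer than $2^{a+1}$ strings $x$ satisfy $\mathsf C(x\mid z)\le a$.
* If $x$ belongs to a list of length $M$ computed from $z$ by a fixed algorithm, then $\mathsf C(x\mid z)\le\log_2M+O(1)$.
* The Kolmogorov–Levin chain rule $\mathsf C(x,y\mid z)=\mathsf C(x\mid z)+\mathsf C(y\mid x,z)+O(\log k)$ holds for strings $x,y$ of length $O(k^2)$, uniformly in $z$.

Modules are encoded by matrices. Kernels, cokernels and composition factors are computed by fixed algorithms.

Call $E\subset R^{(2)}$ *simple* if there is a partition of $R$ into $O(1)$ parts such that membership of a pair in $E$ depends only on the parts containing its ends. A simple set has a description of length $O(k)$. All sets of pairs used below are simple.

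Let $F_E$ record the set $E$ together with the values of $F$ on $E$. Define
$$\kappa(E)=|E|-\mathsf C(F_E\mid k,R,W),$$
and write $\kappa(T)=\kappa(T^{(2)})$ for a vertex set $T$. So $\kappa$ counts the bits saved in describing part of $F$.

For simple sets, the following hold up to additive errors $O(k)$:
$$\kappa(\emptyset)=0,\qquad 0\le\kappa(E')-\kappa(E)\le|E'\setminus E|\quad\text{if }E\subset E', \tag{5}$$
$$\kappa(E)+\kappa(E')\le\kappa(E\cup E')+\kappa(E\cap E'). \tag{6}$$
Statement (5) is immediate. For (6), describe $F_{E\cup E'}$ by first describing $F_E$, and then describing $F_{E'}$ given $F_{E\cap E'}$. The chain rule bounds the length of the second description.

We need a form of Shearer's inequality [20]. Let $E_1,\dots,E_p$ be $O(1)$ simple sets, and put $f=\sum_i1_{E_i}$. Repeatedly replacing two sets by their union and intersection produces the level sets of $f$. So (6) gives
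$$\sum_i\kappa(E_i)\le\sum_{j=1}^p\kappa(\{f\ge j\})+O(k). \tag{7}$$
Now let $G_1\supset G_2\supset\cdots$ be $O(1)$ simple sets, and put $f'=\sum_j1_{G_j}$. Comparing $\{f\ge j\}$ with $G_j$ by (5) gives
$$\sum_i\kappa(E_i)\le\sum_j\kappa(G_j)+\sum_e\big(f(e)-f'(e)\big)_++O(k). \tag{8}$$

Lemma 5 has the following consequence. For every ordering of a set $T\subset R$, there is $I\subset T$ with $|I|=D(T)$ such that every simple $\Gamma\subset T^{(2)}$ satisfies
$$\kappa(T^{(2)}\setminus\Gamma)\le\kappa(T)-\sum_{v\in I}d^+_\Gamma(v)+O(k\log k). \tag{9}$$

If $D(T)=0$, this is (5). Otherwise, choose a composition factor $W'$ of $W$ on $T$ with $H_{D(T)}(T,W'^F)\ne0$. Eliminate all of $T$ in the given order. Lemma 5(i) gives a set $I$ for which the final module is nonzero. We have $|I|=D(T)$, since the complex of the empty set lies in degree $0$.

Specifying $T$, the ordering, $I$, $\Gamma$ and the position of $W'$ in a composition series takes $O(k\log k)$ bits. Given these data and $F$ on $T^{(2)}\setminus\Gamma$, Lemma 5(ii) places $F_\Gamma$ in a computable list of length at most $k^{2k}2^{|\Gamma|-\sum_{v\in I}d_\Gamma^+(v)}$. This proves (9).

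### 5.2 One halving step

For $\rho\ge0$, define
$$\Psi_\rho(T)=\max_{X\subset T}\big(\kappa(X)-\rho|X|\big).$$
Put $n=\lceil4/\varepsilon^2\rceil$ and $\gamma=(n+1)2^{-n}$. Let $g$ be a multiple of $2^n$, to be chosen in terms of $\varepsilon$.

**Lemma 7.** Let $T\subset R$, $t=|T|$ and $\rho\ge0$. There is a random subset $T'\subset T$ with $|T'|\le t/2$ such that
$$2\,\mathbb E D(T')\ge D(T)-O(1), \tag{10}$$
$$4\,\mathbb E\Psi_{\rho/2}(T')\le\Psi_\rho(T)+\frac{2t^2}{\sqrt g}+O(k), \tag{11}$$
$$4\,\mathbb E\kappa(T')\le\kappa(T)-\frac{2\gamma}n\Big(\frac{tD(T)}2-\frac{t^2}{\sqrt n}-\kappa(T)\Big)+\frac{2t^2}{\sqrt g}+O(k\log k). \tag{12}$$

*Proof.* Put $M=ng$. We give each $u\in T$ a label $x(u)\in\mathbb F_2^M$, one bit at a time.

At step $a$, apply Lemma 6 to the classes determined by the first $a-1$ bits. It gives sets $T_{a,-}$ and $T_{a,+}$. Set $x_a=0$ on the first and $x_a=1$ on the second. Extend $x_a$ to $T$ so that each class is split as evenly as possible. This can be done because neither set contains more than half of a class.

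In the end, every label is used $t2^{-M}+O(1)$ times. So in a sum of a bounded function of the labels, we may treat the labels as uniformly distributed. The error is $O(1)$ for sums over vertices and $O(k)$ for sums over pairs.

Let $T'$ be uniformly distributed on the $2M$ sets $T_{a,\pm}$. Lemma 6 gives (10).

**Proof of (11).** Let $X_{a,\pm}\subset T_{a,\pm}$ attain $\Psi_{\rho/2}(T_{a,\pm})$. Let $p(u)$ be the number of these sets containing $u$, and let $f(uv)$ be the number containing both $u$ and $v$.

Fix $u$. Then $f(uv)$ is at most the number of agreements between $x(u)$ and $x(v)$ in $p(u)$ fixed coordinates. For a uniform label $x(v)$, this number is binomial, with mean $p(u)/2$ and standard deviation at most $\sqrt M/2$. Hence
$$\sum_{uv\in T^{(2)}}\Big(f(uv)-\big\lfloor\tfrac12\min(p(u),p(v))\big\rfloor\Big)_+\le\sqrt M\,t^2+O(k).$$

For $1\le j\le M/2$, put $Y_j=\{u:p(u)\ge2j\}$. Then $\sum_j|Y_j|\le\frac12\sum_{a,\pm}|X_{a,\pm}|$. Applying (8) with $G_j=Y_j^{(2)}$, we obtain
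$$\begin{aligned}\sum_{a,\pm}\kappa(X_{a,\pm})&\le\sum_j\kappa(Y_j)+\sqrt M\,t^2+O(k)\\&\le\frac M2\Psi_\rho(T)+\frac\rho2\sum_{a,\pm}|X_{a,\pm}|+\sqrt M\,t^2+O(k).\end{aligned}$$
Rearranging gives (11).

**Proof of (12).** Let $E_a$ be the set of pairs in $T$ whose labels agree in coordinate $a$. By (5) and (6),
$$2M\,\mathbb E\kappa(T')\le\sum_{a=1}^M\kappa(E_a)+O(k). \tag{13}$$

Divide the coordinates into $g$ groups of size $n$. Consider one group, and number its coordinates $1,\dots,n$. Let $\alpha(uv)$ be the number of them in which $u$ and $v$ agree, and put $\Gamma=\{\alpha\le1\}$. Two independent uniform labels have $\alpha\le1$ with probability $\gamma$.

We construct an ordering in which almost every vertex has about half of its $\Gamma$-neighbours ahead of it. Order $T$ lexicographically by
$$y(u)=\big(x_2(u)+x_1(u),\dots,x_n(u)+x_1(u)\big),$$
breaking ties arbitrarily. If $v$ agrees with $u$ only in a coordinate $a\ge2$, then $y(v)$ differs from $y(u)$ only in the corresponding entry. So if $z(u)$ is the number of zeros in $y(u)$, then
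$$d^+_\Gamma(u)\ge z(u)\,t2^{-n}-O(1).$$

For a uniform label, $z$ is binomial with parameters $n-1$ and $\frac12$. The mean of $|z-\frac{n+1}2|$ is therefore at most $1+\frac12\sqrt n\le\sqrt n$. Consequently, **every** $I\subset T$ satisfies
$$\sum_{u\in I}d^+_\Gamma(u)\ge t2^{-n}\Big(\frac{n+1}2|I|-t\sqrt n\Big)-O(k)\ge\gamma\Big(\frac{t|I|}2-\frac{t^2}{\sqrt n}\Big)-O(k).$$

By (7), we have $\sum_{a=1}^n\kappa(E_a)\le\sum_{j=1}^n\kappa(\{\alpha\ge j\})+O(k)$. The set with $j=2$ is $T^{(2)}\setminus\Gamma$. Applying (9) to it gives
$$\sum_{a=1}^n\kappa(E_a)\le\sum_{j\ne2}\kappa(\{\alpha\ge j\})+\kappa(T)-\gamma\Big(\frac{tD(T)}2-\frac{t^2}{\sqrt n}\Big)+O(k\log k). \tag{14}$$

Now sum (14) over the $g$ groups. Within one group, the sets $\{\alpha\ge j\}$ with $j\ne2$ cover a pair $\alpha-1_{\alpha\ge2}$ times. For uniform labels, different groups are independent. So the total multiplicity has mean $g(n/2-1+\gamma)$, which is an integer, and standard deviation at most $n\sqrt g$.

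Apply (8), taking the sets $G_j$ to be $g(n/2-1+\gamma)$ copies of $T^{(2)}$. We obtain
$$\sum_{a=1}^M\kappa(E_a)\le\frac M2\kappa(T)-g\gamma\Big(\frac{tD(T)}2-\frac{t^2}{\sqrt n}-\kappa(T)\Big)+n\sqrt g\,t^2+O(k\log k).$$
Together with (13), this proves (12). ∎

### 5.3 Finding a compressible subgraph

Put $\eta=\varepsilon^3/16$.

**Lemma 8.** Let $k$ be large, and suppose that $H_d(R,W^F)\ne0$ with $d\ge4\varepsilon k$. Then there is $X\subset R$ with
$$|X|\ge\sqrt\eta\,k\qquad\text{and}\qquad\kappa(X)\ge(d/2-2\varepsilon k)|X| .$$

*Proof.* Put $\delta=d/k$ and $\lambda=\delta/2-2\varepsilon\ge0$. Since $\kappa(X)\le|X|^2/2$, it suffices to prove that $\Psi_{\lambda k}(R)>\eta k^2$. Suppose this fails.

Consider pairs $(T,s)$ with $T\subset R$ and $|T|\le s$, where $s=2^{-i}k$ and $i=O(1)$. Define
$$a=\frac{\kappa(T)}{s^2},\qquad b=\frac{\Psi_{\lambda s}(T)}{s^2},\qquad c=\frac{D(T)}s,\qquad \Phi(T,s)=a+\frac b\eta+\frac{2(\delta-c)}\varepsilon .$$
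We always have $a,b\ge-o(1)$ and $c\le1$, so $\Phi\ge-2/\varepsilon-o(1)$. For the pair $(R,k)$ we have $a\le\frac12$, $b\le\eta$ and $c\ge\delta$, so $\Phi(R,k)\le\frac32$.

Suppose that $\Phi(T,s)\le\frac32$. Then, for large $k$,
$$c\ge\delta-\varepsilon,\qquad b\le4\eta/\varepsilon=\varepsilon^2/4 .$$
Put $\tau=|T|/s$. We have $1\ge\tau\ge c\ge3\varepsilon$. The definition of $\Psi$ gives $a\le\lambda\tau+b$. As $1/\sqrt n\le\varepsilon/2$, it follows that
$$\frac{\tau c}2-\frac{\tau^2}{\sqrt n}-a\ge\varepsilon\tau-\frac{\varepsilon^2}4\ge\varepsilon^2 .$$

Lemma 7 with $\rho=\lambda s$ now gives
$$\mathbb E\,\Phi(T',s/2)\le\Phi(T,s)-\frac{2\gamma\varepsilon^2}n+\frac{2(1+1/\eta)}{\sqrt g}+o(1).$$
Choose $g$ large in terms of $\varepsilon$. Then some $T'$ satisfies $\Phi(T',s/2)\le\Phi(T,s)-\gamma\varepsilon^2/n$.

Starting from $(R,k)$, a number of such steps depending only on $\varepsilon$ contradicts the lower bound on $\Phi$. ∎

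### 5.4 Completing the proof

We now write $\kappa_{R,W}$ to show the conditioning. We claim that if $\dim W\le k^{k-|R|}$ and $H_d(R,W^F)\ne0$, then
$$\kappa_{R,W}(R)\ge(d/2-2\varepsilon k)|R|-O(k\log k). \tag{15}$$

If $d<4\varepsilon k$, this follows from (5). Otherwise, take $X$ from Lemma 8, put $Y=R\setminus X$, and eliminate the vertices of $X$ in increasing order. Lemma 5(i) gives a set $I\subset X$ and a module $W'$ on $Y$ with
$$H_{d-|I|}(Y,W'^F)\ne0,\qquad\dim W'\le k^{k-|Y|}.$$

After specifying $X$ and $I$, describe $F$ in three stages.

1. Describe $F$ on $X^{(2)}$. This saves $\kappa_{R,W}(X)$ bits.
2. Describe the edges between $X$ and $Y$. Since $W'\ne0$, Lemma 5(ii) saves $|I||Y|-O(k\log k)$ bits.
3. The module $W'$ can now be computed. Describe $F$ on $Y^{(2)}$ given $W'$. This saves $\kappa_{Y,W'}(Y)$ bits.

Apply (15) recursively to $(Y,W')$. Up to the error terms, the total saving is at least
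$$\Big(\frac d2-2\varepsilon k\Big)|X|+|I||Y|+\Big(\frac{d-|I|}2-2\varepsilon k\Big)|Y|\ \ge\ \Big(\frac d2-2\varepsilon k\Big)|R| .$$
Each round removes at least $\sqrt\eta\,k$ vertices. So there are at most $\eta^{-1/2}$ rounds, and the errors add up to $O(k\log k)$. This proves (15).

Finally, take $R=[k]$ and $W=\mathbf 1$. If $m(F)\le m$, then (3) gives $H_d([k],\mathbf 1^F)\ne0$ for some $d\ge k-m$. By (15), for large $k$,
$$\mathsf C(F\mid k,[k],\mathbf 1)\le\frac{k^2}2-\frac{dk}2+2\varepsilon k^2+O(k\log k)\le\frac{km}2+3\varepsilon k^2 .$$
Fewer than $2^{km/2+3\varepsilon k^2+1}$ graphs satisfy this inequality. Choose $\varepsilon\le\theta/3$, and absorb the finitely many small values of $k$ into $C_\theta$. This proves Theorem 2, and with it Theorem 1. ∎
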